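\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\load}{\mathrm{load}}

\title{Single Sample Prophet Inequalities for Matchings, Bundles,\\ and Intersections of Linear Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study single sample prophet inequalities for buyers who need several resources at once. Buyers arrive in a fixed adversarial order, and each can be served with a bundle of at most $d$ items. Their valuations are independent, and the seller has seen just one sample from each distribution. How much of the optimal welfare can the seller secure?

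A seller who knows the distributions can guarantee a fraction $\frac{1}{d+1}$. With one sample, the best guarantees we know of are $\Omega(1/d^2)$, and $\frac{1}{11.66}$ for matching with edge arrivals, where $d=2$. We prove that one sample is enough for $\frac{1}{d+1}$, and in particular for $\frac13$ with edge arrivals. The same ratio holds for intersections of $d$ linear matroids, and more generally for linear $d$-matchoids and linear matroid $d$-parity. It holds against the expected fractional optimum, and for this benchmark it is exactly optimal whenever $d$ is a prime power.

The algorithm behind this result takes exponential time. For bundles, we also give a polynomial time algorithm with ratio $(\sqrt d-\sqrt{d-1})^2>\frac{1}{4d-2}$, which doubles the previous guarantee for edge arrivals.
\end{abstract}

\section{Introduction and motivation}

Imagine a seller with many different items, facing buyers whose needs come in combinations: both legs of a journey, say, or every link on a route. The buyers show up one at a time, and each must be served or turned away on the spot. Selling one bundle may spoil several others that later buyers would have valued more. Which requests should the seller accept?

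When valuations are drawn independently from known distributions, this is a \emph{prophet inequality} problem, in the tradition of Krengel and Sucheston \cite{KS77}. An algorithm has \emph{competitive ratio} $c$ if its expected welfare is at least $c$ times that of a prophet who sees every valuation in advance. For bundles of at most $d$ items, \cite{DFKL20} obtained the ratio $\frac{1}{4d-2}$, and \cite{CCFPW22} improved it to $\frac1{d+1}$. The best known special case is \emph{matching with edge arrivals}, in which each buyer wants one particular pair of items. Here \cite{GW19} obtained $\frac13$ in bipartite graphs, and \cite{EFGT22} and \cite{MMG23} reached $0.337$ and $0.344$ in general graphs. In another direction, \cite{KW12} obtained $\frac1{4d-2}$ when the accepted buyers must be independent in each of $d$ matroids.

A seller rarely knows the distributions. Azar, Kleinberg and Weinberg \cite{AKW14} asked what can be done with a single sample from each, and for one constraint the answer is now very satisfying. The ratio $\frac12$ is attainable for one item \cite{RWW20}. Nuti and Westbrook \cite{NW24} showed that it is attainable for $k$ identical items by posting the $k^{\text{th}}$ largest sample as a price. Very recently, it was attained for every matroid \cite{ABHM26,ABHHMS26}.

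Much less is known when a buyer touches several constraints. For edge arrivals, \cite{CDF22} obtained $\frac1{16}$ from a single sample, and \cite{KNR22} improved this to $\frac32-\sqrt2\approx\frac1{11.66}$. For bundles of size $d$, the best bound we know of that is independent of the number of items is $\Omega(1/d^2)$, which comes from the algorithm of Korula and P\'al \cite{KP09} through the reduction of \cite{AKW14}. These algorithms run a greedy procedure on the samples. They lose one factor of $d$ because greedy is only a $d$-approximation, and a second one in resolving conflicts online. Marinkovic, Soto and Verdugo \cite{MSV24} do reach $\frac1{d+1}$ with a single sample, but they need the buyers to arrive in uniformly random order. This leaves the following question:

\begin{quote}
\emph{If each buyer uses up to $d$ resources and the arrival order is adversarial, can a seller with one sample per buyer achieve a ratio of order $1/d$? Can she achieve $\frac{1}{d+1}$ itself?}
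\end{quote}

We show that the answer to both parts is yes.

\subsection{Our results}

We use one model for items and linear matroids. Let $V=V_1\oplus\dots\oplus V_m$, where each $V_j$ is a finite-dimensional vector space over a finite field. The fields may differ. By a \emph{subspace} we mean $U=U_1\oplus\dots\oplus U_m$ with $U_j$ a subspace of $V_j$. Sums and intersections are taken componentwise, and $\dim U=\sum_j\dim U_j$. There are finitely many subspaces, and they satisfy the modular law
\[
\dim(U+W)+\dim(U\cap W)=\dim U+\dim W .
\]
An \emph{option} $o$ consists of a value $v_o\ge0$ and a subspace $L_o$ of dimension at most $d$. A buyer's \emph{type} is a finite menu of options. The seller gives each buyer at most one option, and the subspaces she gives out must form a direct sum. This covers the following problems.
\begin{itemize}
\item \emph{Bundles.} Take a one-dimensional $V_j$ for each item $j$. Subspaces are then sets of items, and a sum is direct when the sets are disjoint. Matching with edge arrivals is the case of $d=2$ and one option per buyer.
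\item \emph{Intersections of $d$ linear matroids.} Let $V_j$ carry a representation of the $j^{\text{th}}$ matroid, and give each element the span of its $d$ vectors.\footnote{We discard loops. A matroid that is representable over some field is representable over a finite one \cite{Rado57}, so partition, laminar, graphic and transversal matroids are all allowed.} In a \emph{linear $d$-matchoid} there are any number of matroids, and each element belongs to at most $d$ of them.
\item \emph{Linear matroid $d$-parity.} Take $m=1$, so that each option asks for up to $d$ vectors of the same space.
\end{itemize}

There are $n$ buyers with independent types $X_i\sim\mathcal D_i$. The seller does not know the $\mathcal D_i$, but she starts with an independent sample $Y_i\sim\mathcal D_i$ for each buyer. On arrival, a buyer reveals their identity and type. The arrival order is arbitrary but fixed in advance, and the seller need not know it. For notation only, we number the buyers in order of arrival.

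Our benchmark is a fractional prophet. For a profile of types $C=(C_1,\dots,C_n)$, let $\LP(C)$ be the maximum of $\sum_i\sum_{o\in C_i}v_ox_{i,o}$ over $x\ge0$ satisfying
\begin{equation}\label{eq:lp}
\sum_{o\in C_i}x_{i,o}\le1\quad\text{for all }i,\qquad
\sum_i\sum_{o\in C_i}x_{i,o}\dim(L_o\cap U)\le\dim U\quad\text{for all subspaces }U.
\end{equation}
Every feasible allocation satisfies \eqref{eq:lp}, because its subspaces $L_o\cap U$ form a direct sum inside $U$. So $\LP(X)$ is at least the welfare of the ordinary prophet.\footnote{For bundles, \eqref{eq:lp} is the configuration LP, and it suffices to take $U$ to be a single item. For matroid $2$-parity, it is the relaxation of Vande Vate \cite{VV92}.} Let $x(C)$ be an optimal solution, selected by a fixed deterministic rule that ignores the arrival order. We analyze the following algorithm, whose acceptance probabilities $a_{t,o}(A)$ are defined in Section~\ref{sec:main-proof}.

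\begin{algorithm}[ht]
\caption{Reshuffling the past}\label{alg:main}
Input: the samples $Y_1,\dots,Y_n$\\
$A\leftarrow$ the zero subspace\\
\For{$t=1,\dots,n$}{
For each $s<t$, let $C_s$ be $X_s$ or $Y_s$ according to a fresh fair coin\\
Let $C_t=X_t$, and let $C_s=Y_s$ for $s>t$\\
Propose option $o\in X_t$ with probability $x_{t,o}(C)$, and nothing with the remaining probability\\
If $o$ is proposed, then with probability $a_{t,o}(A)$ give $o$ to buyer $t$ and set $A\leftarrow A+L_o$
}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $d\ge1$, Algorithm~\ref{alg:main} produces a feasible allocation, and its welfare satisfies
\[
\EX[\ALG]=\frac1{d+1}\,\EX[\LP(X)].
\]
\end{theorem}

For bundles, one sample therefore recovers the ratio that \cite{CCFPW22} obtain from the full distributions. For edge arrivals, the single sample ratio rises from $\frac1{11.66}$ to $\frac13$. For intersections of $d\ge2$ linear matroids, the ratio is larger than the $\frac1{4d-2}$ that \cite{KW12} obtain for general matroids with known distributions.\footnote{Our proofs use only that the pairs $(X_i,Y_i)$ are independent and that each is exchangeable. They therefore apply to the two-sided game of Googol \cite{CCES20}, where an adversary writes down both members of every pair.}

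Computing the acceptance probabilities takes exponential time. For bundles, we can avoid this at the cost of a constant factor.

\begin{theorem}\label{thm:fast}
For bundles of size at most $d$, where $d\ge2$, there is a single sample algorithm with
\[
\EX[\ALG]\ge\left(\sqrt d-\sqrt{d-1}\right)^2\EX[\LP(X)].
\]
It solves the configuration LP at most twice per buyer in expectation, so it runs in expected polynomial time when the menus are listed explicitly.
\end{theorem}

This ratio exceeds $\frac1{4d-2}$. At $d=2$ it is $3-2\sqrt2\approx\frac1{5.83}$, twice the ratio of \cite{KNR22}. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no efficient algorithm can improve on it by more than a constant factor, since even offline $d$-set packing is hard to approximate within $\Omega(d)$ \cite{LST25}.

Lastly, the constant in Theorem~\ref{thm:main} cannot be raised. We show this with a version of the affine plane instance of \cite{MMZ24}.

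\begin{theorem}\label{thm:tight}
Let $d$ be a prime power and let $c>\frac1{d+1}$. No online algorithm guarantees $\EX[\ALG]\ge c\,\EX[\LP(X)]$ for bundles of size $d$, even if it knows the distributions.
\end{theorem}

Three limits of these results should be kept in mind. First, Theorem~\ref{thm:tight} concerns the fractional prophet. Against the ordinary prophet, \cite{MSV24} prove an upper bound of $O(\frac{\log d}{d})$ for bundles, and we do not determine the exact ratio. Second, our arrival order may not depend on the realized types, whereas the greedy algorithms above tolerate such dependence. Third, our proof does not cover matroids that are not representable.

\subsection{Our techniques}

Our starting point is the argument of Nuti and Westbrook \cite{NW24}. Like \cite{AKW14,RWW20}, they fix the unordered pairs $\{X_i,Y_i\}$, which leaves one fair coin per buyer to decide which member is real. They then isolate the effect of these coins in de-correlation lemmas that hold however the realizations are paired, and the rest of their proof deals only with expected counts. We follow this plan. Their lemmas are about ranks of numbers, and we need a replacement that applies to arbitrary solutions of a linear program.

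The correlation we have to remove is the following. If we use the samples to choose a bundle for a buyer, that choice may be drawn toward items that happen to be in low demand among the samples. Once the pairs are fixed, those are exactly the items in high demand among the real buyers. Each item may be unlikely to be sold, and yet the chosen items may nearly always be gone.

Our remedy is to forget the coins of the buyers who have already arrived. The seller has seen both members of each of their pairs, so she can toss those coins again. The proposal to buyer $t$ is then independent of the true earlier coins, and we are free to average over them. After averaging, the earlier proposals have the same expected load as the earlier buyers in \emph{one} solution of \eqref{eq:lp}. This is the content of Lemma~\ref{lem:swap}. For bundles, it almost finishes the proof. If every proposal is accepted with probability $\alpha$, then each item is sold with probability at most $\alpha$, and a proposed bundle is available with probability at least $1-d\alpha$. The two requirements meet at $\alpha=\frac1{d+1}$.

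Thinning proposals to an exact acceptance probability is familiar from contention resolution with known distributions \cite{Alaei14,EFGT22}. Conditioning on an unordered past is familiar from random order arrivals \cite{KRTV13}, and profiles that mix real values with samples are used in \cite{ABHM26,ABHHMS26}.

For matroids, a bound on the load is not enough, because accepted vectors can span directions that nobody asked for. We instead bound the expected dimension of $A\cap U$ for every subspace $U$. This type of invariant, and the use of uncrossing to reduce to chains of subspaces, come from the secretary algorithm for linear matroids of Abdi, Banihashem, Hajiaghayi and Mittal \cite{ABHM26}. We add two things. Our bound sets aside room for the samples of the buyers still to come, which is what allows an adversarial order. We also prove Lemma~\ref{lem:insert}, which inserts a whole $d$-dimensional subspace while giving up only $d\alpha$ of the probability.

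\subsection{Further related work}

For XOS valuations, which have no complementarities, constant ratios from a single sample were obtained in \cite{DKLRS24} and improved in \cite{CD26}. When every item has a large supply, one sample gives a ratio close to $1$ \cite{GSW25,FSW26}. Our bundle results concern the opposite case of unit supply.

A framework for combining sample-based algorithms for individual matroids into one for their intersection is given in \cite{FSZ18}. With known distributions, recent work gives guarantees for matchoids \cite{MNV26} and nearly tight hardness for matroid intersection \cite{FPT26}.

\section{A competitive ratio of $\frac1{d+1}$}

This section proves Theorem~\ref{thm:main}. We write $\alpha=\frac1{d+1}$, so that $1-\alpha=d\alpha$.

\subsection{Preliminaries}\label{sec:prelim}

Condition on all the unordered pairs $\{X_i,Y_i\}$. Fix a total order on types, and let \emph{coin $i$} record whether $X_i$ is the first or the second member of its pair. If the two members are equal, the seller tosses this coin herself. The $n$ coins are independent and fair.

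We write $\EX_t$ and $\Pr_t$ for averages over coins $1,\dots,t$ and the seller's other randomness, with coins $t+1,\dots,n$ held fixed. Thus $\EX_t\EX_{t-1}=\EX_t$. When buyer $t$ arrives, the seller knows the first $t$ pairs and all the later samples. She can therefore compute $\EX_{t-1}$ or $\EX_t$ of any function of $X_1,\dots,X_t$ and $Y$, by listing the outcomes of the first $t$ coins.

Let $Y^{(t)}$ be the profile $Y$ with $Y_t$ replaced by $X_t$. Given the coins, Algorithm~\ref{alg:main} proposes $o\in X_t$ with probability
\[
\mu_t(o)=\EX_{t-1}\big[x_{t,o}(Y^{(t)})\big].
\]
The proposal uses fresh randomness, and $\mu_t$ does not depend on coins $1,\dots,t-1$. So under $\Pr_{t-1}$, the proposal is independent of everything the seller has done before.

We need three lemmas, whose proofs are in the appendix. The first is our de-correlation lemma.

\begin{lemma}\label{lem:swap}
For every real function $\varphi$ on options,
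\[
\EX_t\Big[\sum_{o\in X_t}\mu_t(o)\varphi(o)\Big]=\EX_t\Big[\sum_{o\in Y_t}x_{t,o}(Y)\varphi(o)\Big].
\]
\end{lemma}

In words, once coin $t$ is averaged out, the proposal to buyer $t$ looks like that buyer's share of $x(Y)$. The same solution $x(Y)$ appears for every $t$, although the seller solves a different program at each step.

A function $F$ on subspaces is \emph{supermodular} if $F(U)+F(W)\le F(U+W)+F(U\cap W)$ for all $U,W$. For a fixed subspace $A$, the function $U\mapsto\dim(A\cap U)$ is supermodular. This follows from the modular law and the inclusion $(A\cap U)+(A\cap W)\subseteq A\cap(U+W)$. A \emph{chain} is a family of subspaces that is totally ordered by inclusion.

\begin{lemma}\label{lem:uncross}
Let $K$ be a nonempty polytope, and let $F_a(U)$ be affine in $a\in K$ and supermodular in $U$. Suppose that for every probability distribution $\lambda$ supported on a chain, some $a\in K$ has $\EX_{U\sim\lambda}F_a(U)\le0$. Then some $a\in K$ has $F_a(U)\le0$ for all $U$.
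\end{lemma}

This standard uncrossing statement lets us treat one chain at a time. The last lemma handles a chain.

\begin{lemma}\label{lem:insert}
Let $g$ be a function on subspaces with $g(0)=0$ and
\begin{equation}\label{eq:lip}
g(W)-g(U)\le\alpha(\dim W-\dim U)\qquad\text{whenever }U\subseteq W.
\end{equation}
Let $A$ be a random subspace such that $\sigma(U):=g(U)-\EX\dim(A\cap U)$ is nonnegative for all $U$. Let $\dim L\le d$, and let $\lambda$ be a distribution on a chain. Then there is a function $a$ from subspaces to $[0,1]$ such that $a(A)=0$ whenever $A\cap L\ne0$, $\EX[a(A)]=\alpha$, and
\[
\EX_{U\sim\lambda}\EX_A\Big[a(A)\big(\dim((A+L)\cap U)-\dim(A\cap U)\big)\Big]\le\EX_{U\sim\lambda}\big[\alpha\dim(L\cap U)+\sigma(U)\big].
\]
\end{lemma}

Accepting $L$ with probability $\alpha$ necessarily adds $\alpha\dim(L\cap U)$ to the expected dimension of $A\cap U$. It can add more, since $A$ and $L$ may together span new directions in $U$. The lemma says that by choosing the states in which we accept, we can make the existing slack $\sigma$ pay for this excess.

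\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:main-proof}

\begin{proof}
Let $A_t$ be the value of $A$ after buyer $t$, with $A_0=0$. Define
\[
\load_s(U)=\sum_{o\in Y_s}x_{s,o}(Y)\dim(L_o\cap U),\qquad
g_t(U)=\alpha\Big(\dim U-\EX_t\Big[\sum_{s>t}\load_s(U)\Big]\Big).
\]
Each $\load_s$ is monotone and supermodular, and it vanishes at $0$. Hence $g_t(0)=0$, $g_t$ satisfies \eqref{eq:lip}, and $-g_t$ is supermodular. Lemma~\ref{lem:swap} with $\varphi(o)=\dim(L_o\cap U)$ gives
\begin{equation}\label{eq:recursion}
\EX_t\Big[g_{t-1}(U)+\alpha\sum_{o\in X_t}\mu_t(o)\dim(L_o\cap U)\Big]=g_t(U).
\end{equation}

We define the acceptance probabilities by induction on $t$, for all pairs and all outcomes of the coins, so that
\begin{equation}\label{eq:invariant}
\EX_t\big[\dim(A_t\cap U)\big]\le g_t(U)\qquad\text{for every subspace }U.
\end{equation}
For $t=0$, this says that $x(Y)$ satisfies \eqref{eq:lp}.

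Suppose that the first $t-1$ steps are defined and satisfy \eqref{eq:invariant}. Fix coins $t+1,\dots,n$. For each outcome $\omega\in\{1,2\}$ of coin $t$, let $\nu^\omega$ be the law of $A_{t-1}$ under $\Pr_{t-1}$. Let $X_t^\omega$, $\mu^\omega$ and $g^\omega$ be the corresponding values of $X_t$, $\mu_t$ and $g_{t-1}$. By induction,
\[
\sigma^\omega(U):=g^\omega(U)-\EX_{A\sim\nu^\omega}\dim(A\cap U)\ge0 .
\]

We choose the acceptance probabilities for both outcomes together. Let $K$ be the set of families $a=(a^\omega_o)$, indexed by $\omega\in\{1,2\}$ and $o\in X_t^\omega$, of functions from subspaces to $[0,1]$ such that
\begin{equation}\label{eq:admissible}
a_o^\omega(A)=0\ \text{ whenever }A\cap L_o\ne0,\qquad\text{and}\qquad \EX_{A\sim\nu^\omega}[a_o^\omega(A)]=\alpha .
\end{equation}
This is a polytope, and it is nonempty by Lemma~\ref{lem:insert} applied to any chain. If the seller uses $a$, the left side of \eqref{eq:invariant} equals
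\[
\Phi_a(U)=\frac12\sum_\omega\EX_{A\sim\nu^\omega}\Big[\dim(A\cap U)+\sum_{o\in X_t^\omega}\mu^\omega(o)\,a_o^\omega(A)\big(\dim((A+L_o)\cap U)-\dim(A\cap U)\big)\Big].
\]
This is affine in $a$. For fixed $a$, it is an average of functions of the form $U\mapsto\dim(A'\cap U)$, so it is supermodular in $U$. Therefore $F_a=\Phi_a-g_t$ has the form required in Lemma~\ref{lem:uncross}.

Let $\lambda$ be a distribution on a chain. For each $\omega$ and $o$, take $a_o^\omega$ from Lemma~\ref{lem:insert}, applied to $g^\omega$, $\nu^\omega$, $L_o$ and $\lambda$. Then $a\in K$, and
\begin{align*}
\EX_{U\sim\lambda}\Phi_a(U)
&\le\frac12\sum_\omega\EX_{U\sim\lambda}\Big[g^\omega(U)-\sigma^\omega(U)+\sum_{o}\mu^\omega(o)\big(\alpha\dim(L_o\cap U)+\sigma^\omega(U)\big)\Big]\\
&\le\frac12\sum_\omega\EX_{U\sim\lambda}\Big[g^\omega(U)+\alpha\sum_{o}\mu^\omega(o)\dim(L_o\cap U)\Big]\\
&=\EX_{U\sim\lambda}\,g_t(U).
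\end{align*}
The second line uses $\sum_o\mu^\omega(o)\le1$ and $\sigma^\omega\ge0$, and the third is \eqref{eq:recursion}. By Lemma~\ref{lem:uncross}, some $a\in K$ has $\Phi_a(U)\le g_t(U)$ for all $U$.

The seller takes the lexicographically first such $a$, and uses $a_{t,o}=a_o^\omega$ for the true outcome $\omega$ of coin $t$. The finite linear system defining $a$ depends only on the first $t$ unordered pairs and the later samples. So the seller can write it down when buyer $t$ arrives, and she obtains the same $a$ for every outcome of the first $t$ coins. This establishes \eqref{eq:invariant} and completes the induction.

The first condition in \eqref{eq:admissible} makes the allocation feasible. Under $\Pr_{t-1}$ the proposal is independent of $A_{t-1}$, so by the second condition, buyer $t$ receives $o$ with probability exactly $\alpha\mu_t(o)$. Lemma~\ref{lem:swap} with $\varphi(o)=v_o$ now gives
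\[
\EX[\ALG]=\alpha\sum_{t=1}^n\EX\Big[\sum_{o\in X_t}\mu_t(o)v_o\Big]
=\alpha\sum_{t=1}^n\EX\Big[\sum_{o\in Y_t}x_{t,o}(Y)v_o\Big]=\alpha\,\EX[\LP(Y)].
\]
Since $X$ and $Y$ have the same distribution, the theorem follows.
\end{proof}

\section{A polynomial time algorithm for bundles}

This section proves Theorem~\ref{thm:fast}. We regard each $L_o$ as a set of at most $d$ items.

\subsection{Preliminaries}

The expensive quantity in Algorithm~\ref{alg:main} is the probability that a whole bundle is available. We avoid computing it by letting each item decide separately whether to offer itself. An item that offers itself is closed for good, even if the sale falls through. This wastes some items, but it gives an exact formula for the probability that an item is closed.

We keep the notation of Section~\ref{sec:prelim}, and define
\[
\gamma=\sqrt{\frac d{d-1}}-1,\qquad\beta=\frac1{1+\gamma},\qquad
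\ell_t(j)=\EX_t\Big[\sum_{s\le t}\ \sum_{o\in Y_s:\,j\in L_o}x_{s,o}(Y)\Big].
\]
Note that $0<\gamma<1$ and $\gamma\beta=1-\beta$, and that $\ell_t(j)\le1$ by \eqref{eq:lp}.

At time $t$, the seller can produce a random bit with mean $\ell_{t-1}(j)$ by solving one LP. She tosses coins $1,\dots,t-1$ afresh, solves the LP for the resulting sample profile, and outputs $1$ with probability equal to the load that buyers $1,\dots,t-1$ place on $j$.

To \emph{test} item $j$, she draws $N$ with $\Pr(N=k)=\beta(1-\beta)^k$ for $k\ge0$, and produces $N$ such bits independently. The item passes if none of them is $0$. This is a simple Bernoulli factory in the sense of \cite{KO94}. The probability of passing is
\begin{equation}\label{eq:test}
\sum_{k\ge0}\beta(1-\beta)^k\ell_{t-1}(j)^k=\frac{\beta}{1-(1-\beta)\ell_{t-1}(j)}.
\end{equation}

\begin{algorithm}[ht]
\caption{Reshuffling the past, one item at a time}\label{alg:fast}
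Input: the samples $Y_1,\dots,Y_n$\\
Declare every item open\\
\For{$t=1,\dots,n$}{
Form the profile $C$ as in Algorithm~\ref{alg:main}\\
Propose $o\in X_t$ with probability $\gamma\,x_{t,o}(C)$, and nothing with the remaining probability\\
\If{$o$ is proposed}{
Test each open item of $L_o$; every item that passes is \emph{offered} and becomes closed\\
If all the items of $L_o$ were offered in this step, give $o$ to buyer $t$
}
}
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:fast}}

\begin{proof}
Each item is offered at most once, so Algorithm~\ref{alg:fast} produces a feasible allocation. We show by induction that for every item $j$,
\begin{equation}\label{eq:closed}
{\Pr}_t(j\text{ is closed after buyer }t)=(1-\beta)\ell_t(j).
\end{equation}
Both sides vanish when $t=0$. Assume \eqref{eq:closed} for $t-1$, and work under $\Pr_{t-1}$. Option $o$ is proposed with probability $\gamma\mu_t(o)$. The proposal, the tests and the set of open items are independent. Given that $o$ is proposed, an item $j\in L_o$ is open with probability $1-(1-\beta)\ell_{t-1}(j)$, so by \eqref{eq:test} it is offered with probability exactly $\beta$. Hence
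\[
{\Pr}_{t-1}(j\text{ is closed after buyer }t)=(1-\beta)\ell_{t-1}(j)+\gamma\beta\sum_{o\in X_t:\,j\in L_o}\mu_t(o).
\]
Now apply $\EX_t$. Since $\gamma\beta=1-\beta$, Lemma~\ref{lem:swap} with $\varphi(o)=\mathbf 1\{j\in L_o\}$ gives \eqref{eq:closed}.

By a union bound, a proposed option is given to the buyer with probability at least $1-d(1-\beta)$. Applying Lemma~\ref{lem:swap} with $\varphi(o)=v_o$ and summing over $t$, we obtain a competitive ratio of at least
\[
\gamma\big(1-d(1-\beta)\big)=2d-1-(d-1)(1+\gamma)-\frac d{1+\gamma}=2d-1-2\sqrt{d(d-1)}=\left(\sqrt d-\sqrt{d-1}\right)^2 .
\]

Each buyer requires one LP for the proposal and at most $d$ tests. A test uses $\EX[N]=\gamma$ LPs in expectation, and $d\gamma\le\frac{d}{2(d-1)}\le1$.
\end{proof}

\section{Impossibility of beating $\frac1{d+1}$ against the fractional prophet}

The hard instance combines two difficulties. There are $d$ early buyers who fit together fractionally, although any two of them conflict. After them comes a buyer who conflicts with all the others, is almost always absent, and is very valuable when present. The geometry is that of \cite{MMZ24}; we include the short argument because our benchmark is the LP of the realized profile.

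\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let the items be the $d^2$ points of the plane $\mathbb F_d^2$. Its lines have $d$ points each and fall into $d+1$ parallel classes. Each class partitions the points, and lines from different classes meet.

For $i\le d$, the type of buyer $i$ is deterministic: the menu contains every line of class $i$, each with value $1$. Buyer $d+1$ arrives last. With probability $\epsilon$ their menu consists of one line of class $d+1$ with value $1/\epsilon$, and otherwise it is empty.

At most one buyer can be served. An algorithm that serves one of the first $d$ buyers earns $1$. An algorithm that waits earns at most $1$ in expectation, because $X_{d+1}$ is independent of everything it has seen. So $\EX[\ALG]\le1$.

If the last menu is empty, put weight $1/d$ on each option of each of the first $d$ buyers. Every buyer then has total weight $1$, and so does every item. This solution has value $d$. If the last menu is nonempty, the LP has value at least $1/\epsilon$. Thus $\EX[\LP(X)]\ge(1-\epsilon)d+1$, and letting $\epsilon\to0$ proves the theorem.
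\end{proof}

For other values of $d$, we can use the largest prime below $d$. The optimal ratio against the fractional prophet is therefore $(1+o(1))/d$ in general.

\begin{thebibliography}{99}
\small

\bibitem{ABHM26} H. Abdi, K. Banihashem, M. Hajiaghayi, and D. Mittal. On the strong matroid secretary conjecture and beyond. arXiv:2609.19118, 2026.

\bibitem{ABHHMS26} H. Abdi, K. Banihashem, M. Hajiaghayi, Z. Huang, D. Mittal, and S. Singla. As easy as rank one: Optimal algorithms for matroid secretary and single-sample matroid prophet. arXiv:2611.08869, 2026.

\bibitem{Alaei14} S. Alaei. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. \emph{SIAM Journal on Computing}, 2014.

\bibitem{AKW14} P. Azar, R. Kleinberg, and S. M. Weinberg. Prophet inequalities with limited information. \emph{SODA}, 2014.

\bibitem{CDF22} C. Caramanis, P. D\"utting, M. Faw, F. Fusco, P. Lazos, S. Leonardi, O. Papadigenopoulos, E. Pountourakis, and R. Reiffenh\"auser. Single-sample prophet inequalities via greedy-ordered selection. \emph{SODA}, 2022.

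\bibitem{CD26} S. Chawla and T. Dang. Single-sample prophet inequalities: A combinatorial to single-item reduction. arXiv:2610.03660, 2026.

\bibitem{CCES20} J. Correa, A. Cristi, B. Epstein, and J. Soto. The two-sided game of Googol and sample-based prophet inequalities. \emph{SODA}, 2020.

\bibitem{CCFPW22} J. Correa, A. Cristi, A. Fielbaum, T. Pollner, and S. M. Weinberg. Optimal item pricing in online combinatorial auctions. \emph{IPCO}, 2022.

\bibitem{DFKL20} P. D\"utting, M. Feldman, T. Kesselheim, and B. Lucier. Prophet inequalities made easy: Stochastic optimization by pricing nonstochastic inputs. \emph{SIAM Journal on Computing}, 2020.

\bibitem{DKLRS24} P. D\"utting, T. Kesselheim, B. Lucier, R. Reiffenh\"auser, and S. Singla. Online combinatorial allocations and auctions with few samples. \emph{FOCS}, 2024.

\bibitem{EFGT22} T. Ezra, M. Feldman, N. Gravin, and Z. G. Tang. Prophet matching with general arrivals. \emph{Mathematics of Operations Research}, 2022.

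\bibitem{FSW26} M. Faw, S. Singla, and Y. Wang. Online allocation using few samples. arXiv:2609.17343, 2026.

\bibitem{FSZ18} M. Feldman, O. Svensson, and R. Zenklusen. A framework for the secretary problem on the intersection of matroids. \emph{SODA}, 2018.

\bibitem{FPT26} D. Fotakis, C. Platanos, and T. Tolias. A nearly tight lower bound for matroid intersection prophet inequalities. arXiv:2609.20696, 2026.

\bibitem{GSW25} R. Ghuge, S. Singla, and Y. Wang. Single-sample and robust online resource allocation. \emph{STOC}, 2025.

\bibitem{GW19} N. Gravin and H. Wang. Prophet inequality for bipartite matching: Merits of being simple and non adaptive. \emph{EC}, 2019.

\bibitem{KNR22} H. Kaplan, D. Naori, and D. Raz. Online weighted matching with a sample. \emph{SODA}, 2022.

\bibitem{KO94} M. S. Keane and G. L. O'Brien. A Bernoulli factory. \emph{ACM Transactions on Modeling and Computer Simulation}, 1994.

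\bibitem{KRTV13} T. Kesselheim, K. Radke, A. T\"onnis, and B. V\"ocking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. \emph{ESA}, 2013.

\bibitem{KW12} R. Kleinberg and S. M. Weinberg. Matroid prophet inequalities. \emph{STOC}, 2012.

\bibitem{KP09} N. Korula and M. P\'al. Algorithms for secretary problems on graphs and hypergraphs. \emph{ICALP}, 2009.

\bibitem{KS77} U. Krengel and L. Sucheston. Semiamarts and finite values. \emph{Bulletin of the American Mathematical Society}, 1977.

\bibitem{LST25} E. Lee, O. Svensson, and T. Thiery. Asymptotically optimal hardness for $k$-set packing and $k$-matroid intersection. \emph{STOC}, 2025.

\bibitem{MMZ24} W. Ma, C. MacRury, and J. Zhang. Online contention resolution schemes for network revenue management and combinatorial auctions. arXiv preprint, 2024.

\bibitem{MMG23} C. MacRury, W. Ma, and N. Grammel. On (random-order) online contention resolution schemes for the matching polytope of (bipartite) graphs. \emph{SODA}, 2023.

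\bibitem{MNV26} C. MacRury, P. Nuti, and J. Vondr\'ak. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939, 2026.

\bibitem{MSV24} J. Marinkovic, J. Soto, and V. Verdugo. Online combinatorial assignment in independence systems. \emph{IPCO}, 2024.

\bibitem{NW24} P. Nuti and P. Westbrook. Static pricing for single sample multi-unit prophet inequalities. arXiv preprint, 2024.

\bibitem{Rado57} R. Rado. Note on independence functions. \emph{Proceedings of the London Mathematical Society}, 1957.

\bibitem{RWW20} A. Rubinstein, J. Z. Wang, and S. M. Weinberg. Optimal single-choice prophet inequalities from samples. \emph{ITCS}, 2020.

\bibitem{VV92} J. H. Vande Vate. Fractional matroid matchings. \emph{Journal of Combinatorial Theory, Series B}, 1992.

\end{thebibliography}

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:swap}}

For a profile $C$, put $f(C)=\sum_{o\in C_t}x_{t,o}(C)\varphi(o)$. The menu $X_t$ does not depend on coins $1,\dots,t-1$, so
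\[
\sum_{o\in X_t}\mu_t(o)\varphi(o)=\EX_{t-1}[f(Y^{(t)})].
\]
The left side of the lemma is therefore $\EX_t[f(Y^{(t)})]$, and the right side is $\EX_t[f(Y)]$. Reversing coin $t$ preserves $\Pr_t$ and exchanges $Y^{(t)}$ with $Y$, so the two are equal. \qed

\subsection{Proof of Lemma~\ref{lem:uncross}}

There are finitely many subspaces, so the minimax theorem gives
\[
\min_{a\in K}\max_UF_a(U)=\max_\lambda\min_{a\in K}\EX_{U\sim\lambda}F_a(U),
\]
where $\lambda$ ranges over all distributions on subspaces. The maximizers on the right form a compact set. Among them, choose one with the largest value of $\EX_{U\sim\lambda}[(\dim U)^2]$.

Suppose that its support contains incomparable subspaces $U$ and $W$. Remove a small mass from each, and add the same mass to each of $U+W$ and $U\cap W$. By supermodularity, the expectation of $F_a$ does not decrease for any $a$, so the new distribution is also a maximizer. The two new dimensions have the same sum as the old ones, and $\dim(U+W)$ exceeds both old ones. The expected squared dimension therefore increases strictly, a contradiction.

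So the chosen $\lambda$ is supported on a chain, and the right side is at most $0$ by hypothesis. \qed

\subsection{Proof of Lemma~\ref{lem:insert}}

The plan is to assign a cost to each outcome of $A$, bound a truncation of this cost, and accept on the cheapest outcomes.

\paragraph{The cost.} Let $\delta_A(U)=\dim(A\cap(U+L))-\dim(A\cap U)$. If $A\cap L=0$, then
\[
\dim((A+L)\cap U)=\dim(L\cap U)+\dim(A\cap(U+L)),
\]
because the modular law shows that both sides equal $\dim A+\dim L+\dim U-\dim(A+L+U)$. Hence
\begin{equation}\label{eq:split}
\dim((A+L)\cap U)-\dim(A\cap U)=\dim(L\cap U)+\delta_A(U)\qquad\text{if }A\cap L=0 .
\end{equation}

Write the chain as a nondecreasing, right-continuous step function $U(u)$ on $[0,1)$, which takes each value $U$ on an interval of length $\lambda(U)$. Extend it by $U(u)=0$ for $u<0$ and $U(u)=V$ for $u\ge1$. Define the cost
\[
D(A)=\int_{-\infty}^{\infty}\delta_A(U(u))\,du .
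\]
We have $\delta_A(V)=0$ and $\delta_A(0)=\dim(A\cap L)$. So $D(A)=\EX_{U\sim\lambda}\delta_A(U)$ if $A\cap L=0$, and $D(A)=\infty$ otherwise.

\paragraph{The truncated cost.} We claim that for every finite $\theta\ge0$,
\begin{equation}\label{eq:truncated}
\EX\big[\min\{D(A),\theta\}\big]\le d\alpha\theta+\EX_{U\sim\lambda}\sigma(U).
\end{equation}
Let $r=\dim L$. The subspaces $L\cap U(u)$ form a chain from $0$ to $L$. Refine it to a chain $0=L_0\subset L_1\subset\dots\subset L_r=L$ with $\dim L_k=k$. For $1\le k\le r$, let $b_k$ be the least $u$ with $L_k\subseteq U(u)$. Then $0\le b_1\le\dots\le b_r\le1$, and
\[
L\cap U(u)=L_{p(u)},\qquad\text{where }p(u)=|\{k:b_k\le u\}| .
\]
Define
\[
I_k(u)=\dim\big(A\cap(U(u)+L_k)\big)-\dim\big(A\cap(U(u)+L_{k-1})\big),
\]
so that $\delta_A(U(u))=\sum_{k=1}^rI_k(u)$.

If $u\ge b_k$, then $I_k(u)=0$. If $u<b_k$, then $U(u)$ meets both $L_k$ and $L_{k-1}$ in $L_{p(u)}$, so $\dim(U(u)+L_k)=\dim(U(u)+L_{k-1})+1$. In this case the modular law gives
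\begin{align*}
I_k(u)&=1-\big(\dim(A+U(u)+L_k)-\dim(A+U(u)+L_{k-1})\big)\\
&=\mathbf 1\{L_k\subseteq A+U(u)+L_{k-1}\},
\end{align*}
which is nondecreasing in $u$. Thus $I_k$ is the indicator of an interval, possibly empty or unbounded, whose right endpoint is $b_k$. It follows that
\begin{equation}\label{eq:windows}
\min\{D(A),\theta\}\le\sum_{k=1}^r\min\Big\{\int_{-\infty}^{\infty} I_k(u)\,du,\ \theta\Big\}=\sum_{k=1}^r\int_{b_k-\theta}^{b_k}I_k(u)\,du .
\end{equation}

Fix $u<1$, and abbreviate $p=p(u)$ and $q=p(u+\theta)$. The indices $k$ with $b_k-\theta\le u<b_k$ are exactly $p+1,\dots,q$. Their terms telescope, and $L_p\subseteq U(u)$, so
\begin{align*}
\EX\sum_{k=p+1}^qI_k(u)&=\EX\dim\big(A\cap(U(u)+L_q)\big)-\EX\dim(A\cap U(u))\\
&\le g(U(u)+L_q)-g(U(u))+\sigma(U(u))\\
&\le\alpha(q-p)+\sigma(U(u)).
\end{align*}
The first inequality uses $\sigma(U(u)+L_q)\ge0$, and the second uses \eqref{eq:lip}.

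Now integrate over $u<1$. The integral of $q-p$ is $r\theta\le d\theta$, since each index $k$ is counted on an interval of length $\theta$. The integral of $\sigma(U(u))$ is $\EX_{U\sim\lambda}\sigma(U)$, since $\sigma(0)=0$. Together with \eqref{eq:windows}, this proves \eqref{eq:truncated}.

\paragraph{The acceptance rule.} We have
\[
\Pr(D(A)=\infty)\le\EX\dim(A\cap L)\le g(L)\le d\alpha=1-\alpha .
\]
As $A$ takes finitely many values, we can choose a finite $\theta\ge0$ with $\Pr(D(A)<\theta)\le\alpha\le\Pr(D(A)\le\theta)$. Set $a(A)=1$ if $D(A)<\theta$, and $a(A)=0$ if $D(A)>\theta$. If $D(A)=\theta$, set $a(A)$ to a constant in $[0,1]$ that makes $\EX[a(A)]=\alpha$. In particular, $a(A)=0$ whenever $A\cap L\ne0$.

With the convention $0\cdot\infty=0$, we have $\min\{D(A),\theta\}=a(A)D(A)+(1-a(A))\theta$. Taking expectations, and using \eqref{eq:truncated} and $1-\alpha=d\alpha$, we get
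\[
\EX[a(A)D(A)]=\EX\big[\min\{D(A),\theta\}\big]-d\alpha\theta\le\EX_{U\sim\lambda}\sigma(U).
\]
By \eqref{eq:split}, the left side of the inequality in the lemma equals $\alpha\,\EX_{U\sim\lambda}\dim(L\cap U)+\EX[a(A)D(A)]$, which finishes the proof. \qed

\end{document}
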